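\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dft}{\operatorname{def}}
\newcommand{\TV}[1]{\|#1\|_{\mathrm{TV}}}
\title{The Phase Transition of Super-Resolution\\ from Random Fourier Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Suppose that each low-frequency Fourier coefficient of a train of point sources is observed with probability $p$, and that the number of sources is proportional to the bandwidth. We determine the sampling rate at which total-variation minimization becomes stable. For well-separated random sources with random phases there is a critical rate $p_c$, given by a variational formula in which Gaussian noise replaces the random sampling. Above $p_c$, noiseless recovery is exact, and the misplaced mass is at most a constant times the noise level times the squared super-resolution factor. Below $p_c$, the noise amplification diverges. For sources on the Nyquist grid the formula can be evaluated. It shows that $\ell_1$ recovery of random complex signals from a random partial Fourier matrix has exactly the Donoho--Tanner transition of Gaussian matrices.
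\end{abstract}

\section{Introduction}

Well-separated point sources can be recovered from the low end of their spectrum by convex programming, exactly without noise \cite{CF1} and stably with noise \cite{CF2}. The second of these papers closes by asking about stability when only a random part of the low frequencies is available. This is the setting of compressed sensing off the grid \cite{TBSR}. For sources on a grid, it is the problem with which compressed sensing began \cite{CRT}.

The basic question is how many coefficients are needed. Simulations show an abrupt passage from failure to success. On the grid, it occurs where it would for a Gaussian sensing matrix \cite{DT,Mon}. The recovery theorems for Fourier data do not reach this transition, since they give sufficient conditions with logarithmic factors and unspecified constants. This paper proves that the transition exists and identifies it, on and off the grid.

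\subsection{The super-resolution problem with missing frequencies}

Let $f$ be the cut-off frequency and $n=2f+1$. We measure length in Nyquist cells, so the domain is $\mathbb R/n\Z$ and the resolution $\lambda_{\rm lo}=n/f$ is about $2$. Put $e_\omega(t)=e^{2\pi i\omega t/n}$. The signal is
\[
x=\sum_{j=1}^k |a_j|v_j\,\delta_{t_j},\qquad |v_j|=1,\qquad T=\{t_1,\dots,t_k\}.
\]
For $\Omega\subset\{-f,\dots,f\}$ write $\cF_\Omega x=(\int\bar e_\omega\,dx)_{\omega\in\Omega}$. We observe $y=\cF_\Omega x+z$ with $|z|\le\delta$, where $|\cdot|$ is the Euclidean norm, and solve
\begin{equation}\label{tv}
\min_{x'}\ \TV{x'}\quad\text{subject to}\quad|\cF_\Omega x'-y|\le\delta .
\end{equation}
Let $w(t)=\min\{1,\dist(t,T)^2\}$. The \emph{noise amplification} $\cA$ is the least constant such that
\begin{equation}\label{amp}
\int w\,d|x'|\le\cA\,|\cF_\Omega(x'-x)|\qquad\text{whenever }\TV{x'}\le\TV{x}.
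\end{equation}
We set $\cA=\infty$ if $x$ is not the unique solution of \eqref{tv} for $\delta=0$. Inequality \eqref{amp} is the localization estimate of \cite[Lemma 2.1]{CF2}. For a super-resolution factor $\mathrm{SRF}\ge1$, it implies that a solution of \eqref{tv} has mass at most $2\cA\,\mathrm{SRF}^2\delta$ at distance more than $\lambda_{\rm lo}/\mathrm{SRF}$ from the sources.

\subsection{Models and methods}

A \emph{rate-$p$ set} contains each frequency independently with probability $p$. We take $\Omega$ to be a rate-$p$ set, independent of the signal.

\begin{definition}[Source model]
Let $(\zeta_i)_{i\in\Z_n}$ and $(\xi_i)_{i\in\Z_n}$ be independent standard Gaussians, real and complex respectively. A measurable rule, independent of $i$ and $n$, reads $\zeta_{i-R},\dots,\zeta_{i+R}$ and decides whether the cell $[i,i+1)$ holds a source and at what offset. The rule keeps sources at least $\Delta$ apart, and occupies a cell with probability $\rho>0$. A source in cell $i$ has phase $\xi_i/|\xi_i|$. The nonzero magnitudes are arbitrary.
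\end{definition}

Mat\'ern's hard-core thinning of a Poisson process is an example. Note that $\rho\le1/\Delta$ and that $k/n\to\rho$ in probability.

Let $\cH$ be the span of the $e_\omega$ with $|\omega|\le f$, and let $\cH_\Omega$ be the span of those with $\omega\in\Omega$. We identify $q=n^{-1/2}\sum c_\omega e_\omega$ with its coefficient vector $c$. The \emph{certificates with margin $s$} form the convex set
\[
\cC_s=\{q\in\cH:\ q(t_j)=v_j\text{ for all }j,\ \ |q|\le1-sw\}.
\]
Let $g=(g_\omega)$ be independent complex Gaussians with $\E|g_\omega|^2=1$, independent of the signal. For a random polynomial $q=q(\zeta,\xi,g)$, define
\begin{equation}\label{def}
\varphi_\omega(q)=\sqrt{(1-p)\,\E|c_\omega|^2}-\re\E\,\bar g_\omega c_\omega,\qquad
\dft_p(q)=\frac1n\sum_\omega\varphi_\omega(q)_+ .
\end{equation}
The \emph{deficit} $\dft_p(q)$ vanishes when every nonzero coefficient $c_\omega$ has correlation at least $\sqrt{1-p}$ with $g_\omega$. Let $\cD_n(p,s)$ be the infimum of $\dft_p(q)$ over all random $q$ with values in $\cC_s$, and set
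\begin{equation}\label{pc}
p_c=\inf\Big\{p:\ \lim_{n\to\infty}\cD_n(p,s)=0\ \text{ for some }s>0\Big\}.
\end{equation}
The set $\Omega$ plays no part in this definition.

\subsection{Main results}

\begin{theorem}\label{main}
There are positive numerical constants $\Delta_0,c,C$ such that every source model with $\Delta\ge\Delta_0$ satisfies
\begin{equation}\label{order}
c\,\rho\log(1/\rho)\le p_c\le C\rho\log(1/\rho),
\end{equation}
and the following holds for each fixed $p\in(0,1)$ as $n\to\infty$.
\begin{enumerate}
\item[(i)] If $p>p_c$, there is $C_0$, independent of $n$, such that $\P(\cA\le C_0)\to1$. In particular, noiseless recovery is exact with probability tending to one.
\item[(ii)] If $p<p_c$, then $\cA\to\infty$ in probability.
\end{enumerate}
\end{theorem}

Thus stable super-resolution takes $(p_c+o(1))n$ coefficients. This number is of order $k\log(n/k)$, with no factor $\log n$.

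On the grid no separation is needed and the threshold is explicit. Let
\[
p_G(\rho)=\inf_{\lambda>0}\ \rho(1+\lambda^2)+(1-\rho)\,\E(|g_0|-\lambda)_+^2 .
\]
This is the Donoho--Tanner curve for complex signals and Gaussian matrices \cite{MAYB,ALMT}.

\begin{theorem}\label{grid}
Fix $\rho,p\in(0,1)$. Let each entry of $x\in\mathbb C^n$ be nonzero independently with probability $\rho$, with independent uniform phases and arbitrary magnitudes. Observe the discrete Fourier transform of $x$ on a rate-$p$ set, and minimize the $\ell_1$ norm subject to these data. With probability tending to one, $x$ is the unique minimizer if $p>p_G(\rho)$, and is not a minimizer if $p<p_G(\rho)$.
\end{theorem}

Here $n$ runs over all integers, prime or not.

\subsection{Extensions}

\emph{Other convex programs.} The main tool, Lemma~\ref{comp}, is an asymptotic analogue for Fourier sampling of the convex Gaussian min-max theorem \cite{Gor,TOH}. It applies to a general class of smooth, strongly convex objectives built from local terms. The Gaussian theorem leads to a single correlation constraint on the whole vector $c$. Fourier sampling leads to one constraint per frequency. On the grid a symmetry makes the two equivalent, and this explains the universality in Theorem~\ref{grid}.

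\emph{Variable density.} The proof of Lemma~\ref{comp} treats one frequency at a time. That lemma therefore holds unchanged for sampling probabilities $p_\omega$ bounded away from $0$ and $1$, with $p_\omega$ in place of $p$ in $\varphi_\omega$.

\subsection{Related work}

With the full band available, exact recovery holds at separation $1.26\lambda_{\rm lo}$ \cite{FG} and can fail just below $\lambda_{\rm lo}$ \cite{FD}. For random subsets, Tang, Bhaskar, Shah and Recht \cite{TBSR} prove exact recovery from about $k\log k\log n$ coefficients, for any fixed separated support with random phases. Guarantees of that type cannot give a constant sampling rate, because Dirac combs force a factor $\log n$ \cite{CRT}. This is why our supports are random.

The transition for Gaussian matrices is well understood \cite{ALMT,TOH}, and it extends to matrices with independent entries \cite{BLM,OT}. Its appearance for Fourier matrices was documented experimentally in \cite{DT,Mon}. The closest theorems that we know are those of Dudeja, Sen and Lu \cite{DSL} and Wang, Zhong and Fan \cite{WZF}. For nearly deterministic matrices, they prove universality of strongly convex regularized least squares and of approximate message passing, respectively. Those conclusions concern averaged errors on the grid. To our knowledge, the threshold for exact $\ell_1$ recovery had not been established, and no threshold was known off the grid.

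Several techniques below are borrowed. We use leave-one-out analysis \cite{EK}, and choose interpolation parameters adaptively in the spirit of \cite{BM}. The logarithmic gain in \eqref{deloc} is of the kind found by Talagrand \cite{Tal}. Fresh batches of samples come from the golfing scheme \cite{Gro}, and alternating randomization with truncation comes from \cite{dLKK}. The analytic cut-offs in Appendix~\ref{appA} are classical; see \cite{Kis}. Standard concentration inequalities can be found in \cite{BLuM}.

\section{Proof of Theorem~\ref{main}}\label{sec2}

Norms $\|\cdot\|_r$ and inner products refer to normalized Lebesgue measure, and $\dist$ between polynomials refers to $\|\cdot\|_2$. For every real $u$ we have $\sum_{i\in\Z_n}|q(i+u)|^2=|c|^2=n\|q\|_2^2$. The deficit is convex, and
\begin{equation}\label{lip}
|\dft_p(q)-\dft_p(q')|\le2\,(\E\|q-q'\|_2^2)^{1/2}.
\end{equation}
The values of unnamed constants change from line to line.

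The proof has two parts. We first decide when $\cH_\Omega$ contains an approximate certificate. We then spend a few more frequencies to make that certificate exact.

Call $F$ \emph{regular} if
\[
F(c)=\frac\kappa2|c|^2+\sum_{i\in\Z_n}\sum_{l=1}^{l_0}\Phi_l\big(q(i+u_l),\,\xi_i,\,\zeta_{i-R'},\dots,\zeta_{i+R'}\big),
\]
where $\kappa>0$, $l_0$, $R'$, $u_l\in[0,1]$ and $\Phi_l$ do not depend on $n$, and each $\Phi_l$ has the following properties. It is smooth, nonnegative and convex in its first argument $z$. It is invariant under a common rotation of $z$ and $\xi_i$. The derivatives $\nabla_z\Phi_l$ and $\nabla_z^2\Phi_l$ are Lipschitz in all variables jointly. Finally, $\Phi_l(0,\cdot)$ is bounded and Lipschitz. For such $F$ and $M\ge1$, put
\[
\cL_n=\frac1n\min_{q\in\cH_\Omega}F(q),\qquad
\cG_n(M)=\inf_{q}\Big\{\frac1n\E F(q)+M\dft_p(q)\Big\},
\]
where the infimum is over random $q(\zeta,\xi,g)\in\cH$.

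\begin{lemma}\label{comp}
Let $F$ be regular and $p\in(0,1)$. Then $\cL_n-\E\cL_n\to0$ in probability. There is $C=C(F,p)$ such that, for each fixed $M\ge C$,
\[
\cG_n(M)-o(1)\le\E\cL_n\le\cG_n(M)+CM^{-1/2}+o(1).
\]
\end{lemma}

\begin{lemma}\label{limit}
For regular $F$ and fixed $M$, the sequence $\cG_n(M)$ converges.
\end{lemma}

The next two lemmas assume $\Delta\ge\Delta_0$. For an operator $E$ on $\cH$, write $E_{\nu\omega}=\langle Ee_\omega,e_\nu\rangle$.

\begin{lemma}\label{interp}
Values and derivatives on $T$ can be prescribed arbitrarily in $\cH$. There is a projection $A$ on $\cH$, depending only on $T$, with kernel $\{q:q=q'=0\text{ on }T\}$. There is also a certificate $q^\circ\in\cC_{s_0}$. With numerical constants $s_0,C>0$, the norms of $A$ on $L_2$ and $L_\infty$ are at most $C$, and
\[
\|Ae_\omega\|_2^2+|A_{\omega\omega}|+\|q^\circ\|_2^2\le Ck/n .
\]
With probability tending to one, all $|A_{\nu\omega}|$ with $\nu\ne\omega$ and all $|\langle q^\circ,e_\nu\rangle|$ are at most $n^{-1/2+o(1)}$.
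\end{lemma}

For $0<s\le s_0$ we measure the violation of the constraints of $\cC_s$ by
\[
P(q)=\|(|q|-1+sw)_+\|_2^2+\frac1n\sum_j\psi(q(t_j)-v_j),\qquad\psi(z)=\sqrt{1+|z|^2}-1 .
\]

\begin{lemma}\label{pen}
(a) For each $\kappa>0$ there are a regular $F$ and a random $Y\ge0$, with $\E Y\le\kappa$, such that $P-Y\le F/n\le P+\kappa\|q\|_2^2+Y$ on $\cH$.

(b) For each $\theta>0$ there is $C=C(\theta,s)$ such that $\dist(q,\cC_{s/2})^2\le\theta+CP(q)$ on $\cH$.
\end{lemma}

These four lemmas give two implications.
\begin{enumerate}
\item[(A)] If $\cD_n(p,s)\to0$, then $\dist(\cH_\Omega,\cC_{s/2})\to0$ in probability.
\item[(B)] If $\P(\cH_\Omega\cap\cC_s\ne\emptyset)$ does not tend to $0$, then $\cD_n(p,s/2)\to0$.
\end{enumerate}
To see this, take $F$ from Lemma~\ref{pen}(a). In case (A) we have $\cG_n(M)\le2\kappa+o(1)$ for every $M$. Hence $\E\min_{\cH_\Omega}P\le3\kappa+o(1)$. Let $\kappa\to0$ and apply Lemma~\ref{pen}(b).

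In case (B), suppose that the probability is at least $\beta>0$ along a subsequence. By Markov's inequality for $Y$, we have $\cL_n\le3\kappa/\beta$ with probability at least $\beta/2$ along it. Concentration and Lemmas~\ref{comp} and~\ref{limit} give $\lim\cG_n(M)\le3\kappa/\beta$. So for all large $n$ some random $q$ has $\E P(q)+\dft_p(q)\le5\kappa/\beta$. Project it onto $\cC_{s/2}$, use \eqref{lip} and Lemma~\ref{pen}(b), and let $\kappa$ and then $\theta$ tend to zero.

For the second part, call a pair of operators $(Z,E)$ on $\cH$ a \emph{splitting for $\Omega$} if $AZ=0$ and $I-Z-E$ maps into $\cH_\Omega$. Modulo $\cH_\Omega$, it writes a polynomial as a part in $\ker A$ plus an error. The pair $(I-A,A)$ is a splitting for the empty set. In the next two lemmas the signal and $\Omega$ are fixed, $b\in(0,1)$, and $\Omega'$ is an independent rate-$b$ set.

\begin{lemma}\label{corr}
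Fix $b$, $r\ge4$ and $C_1$. Let $(Z,E)$ be a splitting for $\Omega$, with operator norms at most $C_1$, such that for all $\nu\ne\omega$
\[
\|Ze_\omega\|_r\le C_1,\qquad\max\{\|Ee_\omega\|_2^2,|E_{\omega\omega}|\}\le cb/r,\qquad|E_{\nu\omega}|\le n^{-1/2+o(1)} .
\]
With probability tending to one, $\Omega\cup\Omega'$ has a splitting $(Z_\infty,0)$ with $\max_\omega\|Z_\infty e_\omega\|_r\le CC_1$. The constants $c$ and $C$ are numerical.
\end{lemma}

\begin{lemma}\label{repair}
Let $(Z,0)$ be a splitting for $\Omega$ with $\max_\omega\|Ze_\omega\|_4\le C_1$. There is a numerical $c>0$ such that, if $\dist(\cH_\Omega,\cC_s)^2\le c\beta b^4s^2C_1^{-4}$, then $\cH_{\Omega\cup\Omega'}\cap\cC_{s/2}\ne\emptyset$ with probability at least $1-\beta$.
\end{lemma}

The bounds \eqref{order} are proved in Section~\ref{sec:order}. We now deduce (i) and (ii).

Let $p_c<p'<p$. Since $\cD_n$ is nonincreasing in $p$, we have $\cD_n(p',s)\to0$ for some $s\le s_0$. Let $\Omega_1$ be a rate-$p'$ set. By \eqref{order}, $p'/\rho$ exceeds any given numerical constant once $\Delta_0$ is large. Lemma~\ref{corr} therefore applies to $(I-A,A)$ with $b=p'$ and $r=4$, and gives a splitting $(Z,0)$ for $\Omega_1$. By (A) and Lemma~\ref{repair}, adding an independent set of rate $p-p'$ produces a certificate $q\in\cC_{s/4}$, with probability tending to one. The union of the two sets can be coupled inside $\Omega$.

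Now let $\TV{x'}\le\TV x$. Since $q\in\cH_\Omega$ and $\|q\|_2\le1$,
\[
\TV x\ge\re\int\bar q\,dx'+\frac s4\int w\,d|x'|\ge\TV x-|\cF_\Omega(x'-x)|+\frac s4\int w\,d|x'| .
\]
This is \eqref{amp} with constant $4/s$. If $\cF_\Omega x'=\cF_\Omega x$, it follows that $x'$ is supported on $T$. The splitting shows that $\cH_\Omega$ attains arbitrary values on $T$, so $x'=x$. This proves (i).

Let $p<p_c$ and fix $s\le s_0$. By (B), $\cH_\Omega\cap\cC_s$ is empty with probability tending to one. On this event, the maximum of $\re\int\bar q\,dx$ over $q\in\cH_\Omega$ with $|q|\le1-sw$ is less than $\TV x$. By the Hahn--Banach theorem, some $x'$ satisfies
\[
\cF_\Omega x'=\cF_\Omega x,\qquad\TV{x'}<\TV x+sW,\qquad W=\int w\,d|x'| .
\]
If $W=0$ then $\cA=\infty$. Otherwise put $x^0=\sum_jv_j\delta_{t_j}$ and
\[
x''=(1-\epsilon)x-\epsilon sWx^0/k+\epsilon x' .
\]
For small $\epsilon>0$ we have $\TV{x''}\le\TV x$ and $\int w\,d|x''|=\epsilon W$. The large sieve gives $|\cF_\Omega x^0|\le C\sqrt{nk}$. Thus $\cA\ge c\sqrt{k/n}/s$. Since $s$ is arbitrarily small, (ii) follows.

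\subsection{Proof of Lemma~\ref{comp}}

In this section $C$ depends on $F$ and $p$, and $C_M$ also depends on $M$. Neither depends on the large parameter $\Lambda$ introduced next. The $o(1)$ terms refer to $n\to\infty$ with everything else fixed.

\medskip\noindent\emph{Soft constraints.}
Write $\Omega=\{\omega:\eta_\omega\le\eta_*\}$ with independent standard Gaussians $\eta_\omega$. Let $\chi$ be a smooth step, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Call $\Lambda\chi(\Lambda(\eta_\omega-\eta_*))$ the \emph{soft weight} at $\omega$. We consider energies
\begin{equation}\label{energy}
\cE(c)=F(c)+\sum_\nu\Big(\frac{d_\nu}2|c_\nu|^2-\sigma_\nu\re\bar g_\nu c_\nu\Big),
\end{equation}
where each $d_\nu$ is the soft weight or a nonnegative constant, and the $\sigma_\nu\in[0,M]$ are constants. Let $c^*$ be the minimizer.

Given $d=(d_\nu)$, the law of $\cE$ has two symmetries: integer translations, and a common rotation of $c$, $\xi$ and $g$. The second gives $\E[c^*\mid d]=0$. By strong convexity, $c^*$ is a $C_M$-Lipschitz function of the Gaussian vector $(\zeta,\xi,g)$. Hence, for each fixed $m$,
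\begin{equation}\label{mom}
\E\big[\,|c^*_\omega|^m\mid d\,\big]\le C_M\qquad\text{for all }\omega .
\end{equation}
When $\sigma=0$, the constant does not depend on $M$.

Given a deterministic set $J$, let $\cE_J$ be the energy with $\sigma=0$, with soft weights outside $J$, and with $d_\nu=0$ on $J$. Then $\min\cE_J\le n\cL_n\le F(0)\le Cn$. Set the coordinates of its minimizer outside $\Omega$ to zero. Those with $d_\nu=\Lambda$ have total energy at most $Cn/\Lambda$. By \eqref{mom}, the others have expected energy at most $C(|J|+n/\Lambda)$. Since $|\nabla F(c)|\le C(\sqrt n+|c|)$, we obtain
\begin{equation}\label{soft}
\E\Big|\cL_n-\frac1n\min\cE_J\Big|\le C\big(\Lambda^{-1}+|J|/n\big)^{1/2}.
\end{equation}
The squared gradient of $\min\cE_\emptyset$ in $(\zeta,\xi,\eta)$ has expectation $O_\Lambda(n)$, again by \eqref{mom}. The Gaussian Poincar\'e inequality and \eqref{soft} prove that $\cL_n$ concentrates.

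\medskip\noindent\emph{Delocalization.}
Consider any energy \eqref{energy}, and condition on $d$. Let $H=\nabla^2\cE(c^*)$ and $G=H^{-1}$. These are real-linear maps, with $2\times2$ blocks such as $G_{\nu\omega}$, and $\|G\|\le1/\kappa$. The symmetries show that $\E[G_{\nu\omega}\mid d]=0$ for $\nu\ne\omega$, and that $\E[G_{\omega\omega}\mid d]=\Gamma(d)I$ for a scalar $\Gamma(d)$.

Apart from $\kappa I+\operatorname{diag}(d)$, the Hessian is a sum over $i$ of quadratic forms in the values $(q(i+u_l))_l$. Let $B_i$ be the matrix of the $i$th form. The whole array $(B_i)_i$ is a $C_M$-Lipschitz function of $(\zeta,\xi,g)$ in the Euclidean norm.

The two columns of $G$ at frequency $\omega$ are coefficient vectors of two polynomials. Let $V_i=V_i(\omega)$ be the Euclidean norm of the list of their values at the points $i+u_l$. Then $\sum_iV_i^2\le C$. By translation invariance, $\E[V_i^2\mid d]\le C/n$. The identity $\partial G=-G(\partial H)G$ gives the following bounds on gradients in $(\zeta,\xi,g)$:
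\begin{equation}\label{grad}
\sum_i|\nabla V_i|^2\le C\sum_i|\nabla B_i|^2V_i^2\le C_M,\qquad
|\nabla G_{\nu\omega}|^2\le C_M\sum_iV_i(\nu)^2V_i(\omega)^2 .
\end{equation}
The first uses the Lipschitz bound for each $B_i$. The second uses it for the linear combination of the $B_i$ that occurs in $\partial G_{\nu\omega}$.

Apply the Gaussian logarithmic Sobolev inequality, $\E V^2\log(V^2/\E V^2)\le2\E|\nabla V|^2$, to each $V_i$ and sum over $i$. This yields $\E[\sum_iV_i^2\log_+(nV_i^2)\mid d]\le C_M$. Splitting according to whether $V_i^2>n^{-1/2}$, we find
\begin{equation}\label{deloc}
\E\Big[\sum_iV_i^4\,\Big|\,d\Big]\le\frac{C_M}{\log n}.
\end{equation}
By \eqref{grad} and the Poincar\'e inequality, every block $G_{\nu\omega}$ has conditional variance at most $C_M/\log n$.

\medskip\noindent\emph{The response to one frequency.}
Suppose now that $d_\omega=\sigma_\omega=0$. We show that $\Gamma(d)$ concentrates too. For $\nu\ne\omega$, the derivative $\partial c^*/\partial d_\nu$ is $-G$ applied to the vector with the single entry $c_\nu^*$. So the derivative of an entry of $G_{\omega\omega}$ in $d_\nu$ is at most
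\[
C\|G_{\nu\omega}\|^2+|(GQ)_\nu|\,|c^*_\nu| .
\]
Here the vector $Q$ accounts for the change in the $B_i$. It does not depend on $\nu$, and $|Q|^2\le C\sum_iV_i^4$. Take conditional expectations before squaring. By \eqref{mom} and \eqref{deloc},
\[
\sum_{\nu\ne\omega}\Big|\frac{\partial\Gamma}{\partial d_\nu}\Big|^2\le C\max_{\nu\ne\omega}\E\big[\|G_{\nu\omega}\|^2\mid d\big]+C_M\E\big[|Q|^2\mid d\big]\le\frac{C_M}{\log n}.
\]
The Poincar\'e inequality in $\eta$ now gives $\E\|G_{\omega\omega}-\gamma I\|^2=o(1)$, where $\gamma=\E\Gamma$. We have $1/C\le\gamma\le C$, because $H_{\omega\omega}^{-1}\preceq G_{\omega\omega}\preceq I/\kappa$ and $d_\omega=0$.

Let $\Psi(z)=\min\{\cE(c):c_\omega=z\}$, with the minimum attained at $c(z)$. The Hessian of $\Psi$ is the inverse of the block $G_{\omega\omega}$ computed at $c(z)$, so it lies between $I/C$ and $CI$. Strong convexity gives $|c(z)-c^*|\le C|z-c^*_\omega|$. By the resolvent identity, the blocks at $c(z)$ and at $c^*$ differ by at most $C|z-c_\omega^*|\max_iV_i$. Therefore
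\[
\Big|\Psi(z)-\min\cE-\frac{|z-c^*_\omega|^2}{2\gamma}\Big|\le CX\,(1+|z-c_\omega^*|)^3,\qquad X=\max_iV_i+\|G_{\omega\omega}-\gamma I\|,
\]
and $\E X^2=o(1)$.

Now add to $\cE$ a term $\frac a2|c_\omega|^2-\sigma\re\bar g_\omega c_\omega$, with $a\ge0$ and $0\le\sigma\le M$. For $\Psi$ and for its quadratic approximation, the new minimum is attained at $|z|\le C_M(|c^*_\omega|+|g_\omega|)$. The variable $g_\omega$ is independent of $\cE$. Minimizing the quadratic and using \eqref{mom}, we see that the expected minimum increases by
\begin{equation}\label{inc}
\frac{a\,\E|c_\omega^*|^2-\gamma\sigma^2}{2(1+\gamma a)}+o(1).
\end{equation}
The error is uniform in $\omega$, $a$, $\sigma$ and the choice of the energy \eqref{energy}.

\medskip\noindent\emph{Replacing the frequencies one by one.}
Let $a$ be the soft weight and $\sigma=0$. Averaged over $a$, the increment \eqref{inc} equals
\[
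\frac{(1-p)\,\E|c^*_\omega|^2}{2\gamma}
\]
up to an error $C_M/\Lambda+o(1)$. We get the same increment, up to $o(1)$, by adding instead
\begin{equation}\label{eff}
\frac{a_\omega}2|c_\omega|^2-\sigma_\omega\re\bar g_\omega c_\omega+\frac{(1-p)\sigma_\omega^2}{2a_\omega},\qquad a_\omega=\frac{1-p}{p\gamma}.
\end{equation}
This holds for \emph{any} $\sigma_\omega\in[0,M]$, and $a_\omega\in[1/C,C]$ is deterministic.

Starting from $\cE_J$, replace the soft terms by \eqref{eff} one at a time. Each $\sigma_\omega$ may be chosen after $a_\omega$ is known. At the end, $\Omega$ has disappeared. An expected minimum is a minimum over random $q$ of the expectation. Writing $m_\omega=\E|c_\omega|^2$, we conclude that, up to an error $n(C_M/\Lambda+o(1))$,
\begin{equation}\label{swap}
\E\min\cE_J=\inf_q\Big\{\E F(q)+\sum_{\omega\notin J}\Big(\frac{a_\omega m_\omega}2+\frac{(1-p)\sigma_\omega^2}{2a_\omega}-\sigma_\omega\re\E\bar g_\omega c_\omega\Big)\Big\}.
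\end{equation}
Each summand is at least $\sigma_\omega\varphi_\omega(q)$, with equality if $\sigma_\omega=a_\omega\sqrt{m_\omega/(1-p)}$.

For the lower bound, take $J=\emptyset$. By the minimax theorem there is $\sigma\in[0,M]^n$ with
\begin{equation}\label{mm}
n\cG_n(M)=\inf_q\Big\{\E F(q)+\sum_\omega\sigma_\omega\varphi_\omega(q)\Big\}.
\end{equation}
Use this $\sigma$ in \eqref{swap}, recall that $\min\cE_\emptyset\le n\cL_n$, and let $\Lambda\to\infty$ after $n\to\infty$.

For the upper bound, let $q$ attain $\cG_n(M)$. Comparison with $q=0$ gives $\sum m_\omega\le Cn$. Hence $J=\{\omega:m_\omega>M\}$ has at most $Cn/M$ elements. Outside $J$, choose the $\sigma_\omega$ that give equality for this $q$. They are at most $C\sqrt M\le M$ when $M$ is large. The right side of \eqref{swap} is then at most $n\cG_n(M)$, and \eqref{soft} completes the proof.

\subsection{Proof of Lemma~\ref{corr}}\label{sec:corr}

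For a rate-$b$ set, let $N$ be the Fourier multiplier with symbol $N_\nu=1-b^{-1}\mathbf 1\{\nu\text{ is in the set}\}$. Then $q-Nq$ has spectrum in the set. The $N_\nu$ are independent and centered, with $\E N_\nu^2\le1/b$ and $|N_\nu|\le1/b$.

Take independent sets of rates $b_i=2^{-i-1}b$, $i\ge0$, coupled inside $\Omega'$, with multipliers $N_i$. Starting from $(Z_0,E_0)=(Z,E)$, define
\[
Z_{i+1}=Z_i+Z_iN_iE_i,\qquad E_{i+1}=E_iN_iE_i .
\]
Each pair is a splitting for $\Omega\cup\Omega'$. Indeed, modulo $\cH_{\Omega\cup\Omega'}$ we have $E_iq\equiv N_iE_iq\equiv(Z_i+E_i)N_iE_iq$. Let $\mu_i$ be the largest modulus of an off-diagonal entry of $E_i$, and let $z_i=\max_\omega\|Z_ie_\omega\|_r$.

\medskip\noindent\emph{First phase.}
Let $C_2$ be a large numerical constant. Put $\alpha_i=r^{-2^i}$ and $\ell_i=\alpha_ib_i/(2C_2)$, so that $\ell_{i+1}=C_2\ell_i^2/b_i$. Let $i_*$ be the first index with $\alpha_i\le\log^{-20}n$. Then $2^{i_*}=O(\log\log n)$. For $i\le i_*$, the quantities $1/\ell_i$, $1/b_i$, $\|E_i\|$ and $\|Z_i\|$ are at most $\exp(O(2^i))=n^{o(1)}$. We prove by induction that, with probability $1-o(1)$,
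\begin{equation}\label{ind}
\max_\omega\max\{\|E_ie_\omega\|_2^2,|(E_i)_{\omega\omega}|\}\le\ell_i,\qquad\mu_i\le n^{-1/2+o(1)},\qquad z_i\le CC_1 .
\end{equation}
The case $i=0$ is the hypothesis. Condition on the earlier sets and drop the index $i$. Let $(X,r')$ be $(E,2)$ or $(Z,r)$, and put $h=\max_\nu\|Xe_\nu\|_{r'}$. Expand
\[
XNEe_\omega=N_\omega E_{\omega\omega}Xe_\omega+\sum_{\nu\ne\omega}N_\nu E_{\nu\omega}Xe_\nu .
\]
The first term has norm at most $h\ell/b_i$. For the sum we use Bernstein's inequality in moment form:
\begin{equation}\label{bern}
\Big(\E\Big|\sum N_\nu y_\nu\Big|^r\Big)^{1/r}\le C\sqrt{r/b_i}\,|y|+C(r/b_i)\max_\nu|y_\nu| .
\end{equation}
Apply it at each point $t$ and use Minkowski's inequality. The expected $L_r$ norm of the sum is at most
\[
Ch\sqrt{r\ell/b_i}+C(r/b_i)\mu hn^{1/r}.
\]
For $r'=2$, a variance computation gives $h\sqrt{\ell/b_i}$.

The norm of the sum is a convex function of the sampling indicators. Since $\|q\|_{r'}\le n^{1/2-1/r'}\|q\|_2$ on $\cH$, its Lipschitz constant is at most $\mu\|X\|n^{1/2-1/r'}/b_i=n^{-1/r'+o(1)}$. By Talagrand's concentration inequality for convex Lipschitz functions, with probability $1-n^{-2}$,
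\[
\|XNEe_\omega\|_{r'}\le Ch\sqrt{r'\ell/b_i}+n^{-1/r+o(1)}\qquad\text{for all }\omega .
\]
This gives $\|E_{i+1}e_\omega\|_2^2\le\ell_{i+1}$ and $z_{i+1}\le z_i(1+C\sqrt{r\alpha_i})+n^{-1/r+o(1)}$. The product of the factors $1+C\sqrt{r\alpha_i}$ is bounded by a numerical constant.

Finally, $(ENE)_{\omega'\omega}=\sum_\nu N_\nu E_{\omega'\nu}E_{\nu\omega}$. Leave out the term with $\nu=\omega=\omega'$, which is at most $\ell^2/b_i$. The remaining coefficients have sum of squares at most $2\mu^2$. By Hoeffding's inequality, they contribute at most $C\mu\sqrt{\log n}/b_i$ to every entry, with probability $1-n^{-2}$. This bounds the diagonal entries by $\ell_{i+1}$ and gives $\mu_{i+1}\le C\mu_i\sqrt{\log n}/b_i$. So \eqref{ind} holds up to $i_*$.

\medskip\noindent\emph{Second phase.}
For $i\ge i_*$ a cruder estimate suffices. Let $\epsilon_i=\max_\omega\|E_ie_\omega\|_2$. For $m\ge r$, the Khintchine and Minkowski inequalities bound the $m$th root of $\E\|XN_iE_ie_\omega\|_{r'}^m$ by $C\sqrt m\,h\epsilon_i/b_i$. Take $m$ to be a multiple of $i+\log n$. With probability $1-o(1)$, for all $i\ge i_*$ and all $\omega$,
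\[
\|XN_iE_ie_\omega\|_{r'}\le\beta_ih/4,\qquad\beta_i=C_b\,4^i\epsilon_i\log n .
\]
Thus $\beta_{i+1}\le\beta_i^2$ and $z_{i+1}\le(1+\beta_i)z_i$, while $\beta_{i_*}=o(1)$. So $E_i\to0$, and $Z_i$ converges to the required $Z_\infty$.

\subsection{Proof of Lemma~\ref{repair}}

We need a way to truncate without leaving the band. It is proved in Appendix~\ref{appA}.

\begin{lemma}\label{trunc}
For $u\in\cH$ and $\lambda>0$ there is $\tilde u\in\cH$ with $\|\tilde u\|_\infty\le C\lambda$ and $\|u-\tilde u\|_2\le C\|(|u|-\lambda)_+\|_2$.
\end{lemma}

Bernstein's inequality for derivatives shows that $|u|\le C\|u\|_\infty w$ whenever $Au=0$. Hence
\begin{equation}\label{pert}
q\in\cC_s,\quad Au=0,\quad\|u\|_\infty\le cs\qquad\Longrightarrow\qquad q-u\in\cC_{s/2}.
\end{equation}
Write $\equiv$ for equality modulo $\cH_{\Omega\cup\Omega'}$. Choose $q\in\cC_s$ closest to $\cH_\Omega$, and $h_0\equiv q$ with $\|h_0\|_2=\dist(\cH_\Omega,\cC_s)$. Take $b_i$ and $N_i$ as in Section~\ref{sec:corr}, and let $\lambda_i=c'2^{-i}s$ for a small numerical $c'$.

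Given $h_i$, put $u_i=ZN_ih_i$. Then $u_i\equiv h_i$ and $Au_i=0$. The Khintchine and Minkowski inequalities give, conditionally on $h_i$,
\[
\E\|u_i\|_4^4\le CC_1^4b_i^{-4}\|h_i\|_2^4 .
\]
Let $\tilde u_i$ be the truncation of $u_i$ at level $\lambda_i$, and set $h_{i+1}=(I-A)(u_i-\tilde u_i)$. Then
\[
h_i\equiv(I-A)\tilde u_i+h_{i+1},\qquad\|h_{i+1}\|_2^2\le C\|u_i\|_4^4/\lambda_i^2 .
\]
By Markov's inequality, with probability at least $1-\beta$ we have for all $i$
\[
\|h_{i+1}\|_2^2\le K2^{7i}\|h_i\|_2^4,\qquad K=CC_1^4/(\beta b^4s^2).
\]
The numbers $K2^{7(i+1)}\|h_i\|_2^2$ are therefore at most squared at each step, and the first is below $1/2$ by hypothesis. So $h_i\to0$. The polynomial $q-\sum_i(I-A)\tilde u_i$ lies in $\cH_{\Omega\cup\Omega'}$, and it lies in $\cC_{s/2}$ by \eqref{pert}.

\subsection{Proof of \eqref{order}}\label{sec:order}

\emph{Upper bound.} Let $r=\lceil6\log(1/\rho)\rceil$ and $b=C_3r\rho$, with $C_3$ a large numerical constant. Lemma~\ref{corr}, applied to $(I-A,A)$, gives a splitting $(Z,0)$ for a rate-$b$ set with $\|Ze_\omega\|_r\le C$. Let $N$ come from a second rate-$b$ set, and put $u=ZNq^\circ\equiv q^\circ$. By \eqref{bern} and Lemma~\ref{interp}, conditionally on a typical signal and on $Z$,
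\[
(\E\|u\|_r^r)^{1/r}\le C\sqrt{r\rho/b}+o(1)\le\lambda/e,\qquad\lambda=c's_0 .
\]
Truncate $u$ at level $\lambda$. Then $\E\|u-\tilde u\|_2^2\le Ce^{-r}\le C\rho^6$. By \eqref{pert}, the polynomial $q^\circ-(I-A)\tilde u$ lies in $\cC_{s_0/2}$, and it is congruent to $(I-A)(u-\tilde u)$. For small $\rho$, Lemma~\ref{repair} now applies with a third set of rate $\rho$. Hence a set of rate $2b+\rho$ supports a certificate in $\cC_{s_0/4}$ with probability at least $1/2$. By (B), $p_c\le2b+\rho$.

\medskip\noindent\emph{Lower bound.} Let $q\in\cC_0$ be random with $\dft_p(q)=o(1)$. Extend $g$ to all integer frequencies. For $0\le m<n$, evaluate the map $q$ at the phases $v_j\bar e_m(t_j)$ and the noise $(g_{\omega+m})_\omega$, and multiply the result by $e_m$. These inputs have the original law. Let $q^\sharp$ be the average of the $n$ outputs.

The polynomial $q^\sharp$ uses fewer than $2n$ frequencies, is bounded by $1$, and equals $v_j$ at $t_j$. By convexity, its coefficients satisfy $m_\omega=\E|c_\omega|^2\le1$ and $\sum_\omega(\varphi_\omega)_+=o(n)$. With $\tau_\omega=\sqrt{m_\omega/(1-p)}$ we have the identity
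\begin{equation}\label{id}
\E|c_\omega-\tau_\omega g_\omega|^2=p\tau_\omega^2+2\tau_\omega\varphi_\omega .
\end{equation}
Thus $q^\sharp=S+u$, where $S=n^{-1/2}\sum\tau_\omega g_\omega e_\omega$ is a Gaussian field of constant variance $a^2$, and $\E\|u\|_2^2\le pa^2+o(1)$.

Pair $q^\sharp$ with the measure $n^{-1}\sum v_j\delta_{t_j}$, which is independent of $S$. Each Fourier coefficient of this measure has mean square $\rho/n$, so $\rho^2\le2\rho\,\E\|u\|_2^2$. Also $|u|\ge(|S|-1)_+$. Therefore
\[
p+o(1)\ge\max\big\{\rho/(2a^2),\ \E(|g_0|-1/a)_+^2\big\}.
\]
If $a^{-2}\ge\frac14\log(1/\rho)$, the first term is at least $\frac18\rho\log(1/\rho)$. Otherwise the second is at least $e^{-(1+1/a)^2}\ge e^{-2}\sqrt\rho$. This proves the lower bound.

\section{Proof of Theorem~\ref{grid}}

We now work on $\Z_n$ with normalized counting measure. The space $\cH$ consists of all functions, $w=\mathbf 1_{T^c}$, and $A$ is multiplication by $\mathbf 1_T$. The proofs of Lemmas~\ref{comp}, \ref{pen}(a), \ref{corr} and~\ref{repair} apply with all offsets $u_l=0$. Lemma~\ref{trunc}, implication \eqref{pert} and the bound $\dist(q,\cC_s)^2\le CP(q)$ hold pointwise, and $s=0$ is allowed. Hence (A) holds. So does (B), along the subsequence in question, without any use of Lemma~\ref{limit}. We write $g(t)=n^{-1/2}\sum g_\omega e_\omega(t)$. These values are independent standard complex Gaussians.

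\medskip\noindent\emph{Failure.}
Suppose that $x$ is a minimizer with probability bounded below along a subsequence. By duality, $\cH_\Omega$ then meets $\cC_0$. By (B) there are random $q\in\cC_0$ with $\dft_p(q)\to0$ along the subsequence. Average over modulations as in Section~\ref{sec:order}, now reading frequencies modulo $n$. Then $m_\omega$ and $\varphi_\omega$ do not depend on $\omega$, and $\rho\le m_\omega\le1$. By \eqref{id},
\[
\E\|g-q^\sharp/\tau\|_2^2\le p+o(1).
\]
Since $q^\sharp\in\cC_0$, the left side is at least $\rho(1+\tau^{-2})+(1-\rho)\E(|g_0|-1/\tau)_+^2\ge p_G(\rho)$. So $p\ge p_G(\rho)$.

\medskip\noindent\emph{Success.}
Let $p_G(\rho)<p'<p$. Choose $\tau,s>0$ so that the pointwise projection $q$ of $\tau g$ onto $\cC_s$ satisfies $\E|q(0)-\tau g(0)|^2\le p'\tau^2$. The values of $q-\tau g$ are independent and centered, so the same bound holds for each coefficient. It follows that, at rate $p'$,
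\[
2\tau\varphi_\omega\le\E|c_\omega-\tau g_\omega|^2-p'\tau^2\le0 .
\]
By (A), $\dist(\cH_{\Omega_1},\cC_{s/2})\to0$ in probability for a rate-$p'$ set $\Omega_1$.

It remains to find a splitting to which Lemma~\ref{corr} applies. Let $D$ be the orthogonal projection onto $\cH_{\Omega_1}$. For a fixed large integer $m$, put
\[
E=A(I-ADA)^m,\qquad Z=I-E-DA\sum_{j<m}(I-ADA)^j .
\]
Summing the geometric series gives $AZ=0$, so $(Z,E)$ is a splitting for $\Omega_1$. Moreover $0\preceq E\preceq I$, and $\|E^{1/2}AD\|^2\le\max_{0\le t\le1}t(1-t)^m\le1/m$.

Extend the phase vector $v$ by zero. With probability tending to one, $v$ is within $o(1)$ of $ADq_0$ for some $q_0$ with $\|q_0\|_2\le1+o(1)$. The phases are independent of $E$, and $\E E_{\omega\omega}$ does not depend on $\omega$, by modulation. Hence
\[
\E E_{\omega\omega}=\frac1n\E\operatorname{tr}E=\E\|E^{1/2}v\|_2^2\le\frac1m+o(1).
\]
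The next lemma is proved in Appendix~\ref{appC}.

\begin{lemma}\label{word}
Let $W$ be a fixed product of factors $A$ and $D$. With probability tending to one, the following hold for all $\nu\ne\omega$. We have $|W_{\nu\omega}|\le n^{-1/2+o(1)}$ and $\|We_\omega\|_4\le C_W$. Also, $W_{\omega\omega}$ is within $o(1)$ of its conditional mean given $\mathbf 1\{\omega\in\Omega_1\}$.
\end{lemma}

Consequently $\|Ee_\omega\|_2^2\le E_{\omega\omega}\le2/(m\min\{p',1-p'\})$ for all $\omega$, with probability tending to one. For large $m$, Lemma~\ref{corr} applies with $r=4$ and $b=(p-p')/2$. Lemma~\ref{repair}, with another set of the same rate, then gives a certificate in $\cC_{s/4}\cap\cH_\Omega$. Unique recovery follows as in the proof of Theorem~\ref{main}(i).

\section{Discussion}

A random set of frequencies of rate $p$ supports a certificate when some certificate can be correlated with white noise, at level $\sqrt{1-p}$, at almost every frequency. On the grid this principle yields the Gaussian phase transition. Off the grid it yields the threshold for stable super-resolution.

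The off-grid result has several limits. The separation constant $\Delta_0$ is large, and we have not computed it. The formula \eqref{pc} is variational, and we know no closed form for it. Below $p_c$ we prove instability. We expect noiseless recovery to fail there as well, but prove this only on the grid. Finally, \eqref{amp} controls misplaced mass. We have not shown that the full smoothed $L_1$ error of \cite{CF2} obeys a bound uniform in $n$ down to $p_c$.

\appendix
\section{Proofs of Lemmas~\ref{interp}, \ref{trunc} and~\ref{pen}}\label{appA}

\subsection{Proof of Lemma~\ref{interp}}

We follow the kernel construction of \cite{CF1}. Let $K$ be an even Schwartz function with $K(0)=1$ and with $\hat K\ge0$ supported in $[-1/4,1/4]$. Then $|K(t)|\le1-c\min\{1,t^2\}$, and the $n$-periodization $K_n$ lies in $\cH$. Define
\[
Sq=(q(t_j),q'(t_j))_j,\qquad U_0(\alpha,\beta)=\sum_j\alpha_jK_n(\cdot-t_j)+\beta_jK_n'(\cdot-t_j)/K''(0).
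\]
The absolute row and column sums of $SU_0-I$ are at most $C/\Delta\le1/2$. Hence $U=U_0(SU_0)^{-1}$ is a right inverse of $S$. It is bounded from $\ell_r$ to $L_r(dt)$ for $1\le r\le\infty$, and $S$ is bounded in the other direction on $\cH$.

Put $A=US$ and $q^\circ=U(v,0)$. The norm bounds follow, and $|A_{\omega\omega}|\le\|Ae_\omega\|_1\le Ck/n$. Where $t_j$ is the nearest source, $q^\circ-v_jK(\cdot-t_j)$ is $O(1/\Delta)$ in $C^2$, and it has a double zero at $t_j$. So $q^\circ\in\cC_{s_0}$. Each coefficient $\langle q^\circ,e_\nu\rangle$ is a combination of the $v_j$ with weights $O(1/n)$, and Hoeffding's inequality bounds it.

Translation invariance gives $\E A_{\nu\omega}=0$ for $\nu\ne\omega$. Changing one $\zeta_i$ removes and inserts $O(R)$ sources, giving new operators $S',U',A'$. Let $\tilde q$ be $Ae_\omega$ without the kernels of the removed sources. Then $\tilde q-Ae_\omega$ is $O_R(1)$ in $L_1(dt)$, and $S'(e_\omega-\tilde q)$ is $O_R(1)$ in $\ell_1$. Since $A'e_\omega-\tilde q=U'S'(e_\omega-\tilde q)$, the entry $A_{\nu\omega}$ changes by $O_R(1/n)$. McDiarmid's inequality finishes the proof.

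\subsection{Proof of Lemma~\ref{trunc}}

Fix smooth, compactly supported functions of $\omega/n$ as Fourier symbols. The first equals $1$ on $[1/8,1]$ and vanishes below $-1/8$. It splits any function as $u=u_++u_-$. For $u\in\cH$, the two parts have spectra in $[-n/8,f]$ and $[-f,n/8]$. The second equals $1$ on $[-1/8,1]$ and vanishes below $-1/4$. Call its multiplier $M_+$, and let $M_-$ be the mirror image. The kernels have bounded $L_1$ norms and first moments.

If $O_\pm$ are bounded functions with nonnegative spectrum and $u\in\cH$, then
\begin{equation}\label{cut}
\tilde u=M_+(\bar O_+u_+)+M_-(O_-u_-)\in\cH,\qquad u-\tilde u=M_+\big((1-\bar O_+)u_+\big)+M_-\big((1-O_-)u_-\big).
\end{equation}
Write $u$ as a function bounded by $\lambda$ plus one of $L_2$ norm $\epsilon=\|(|u|-\lambda)_+\|_2$. Splitting both shows that $\|(|u_\pm|-\lambda')_+\|_2\le C\epsilon$, where $\lambda'=C\lambda$. Let $O_\pm$ be the outer function with modulus $\min\{1,2\lambda'/|u_\pm|\}$ and positive mean. Then
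\[
\|1-O_\pm\|_2^2\le2\Big(1-\frac1n\int O_\pm\Big)\le\frac2n\int\log_+\frac{|u_\pm|}{2\lambda'}\le C\epsilon^2/\lambda'^2 .
\]
Hence $\|\tilde u\|_\infty\le C\lambda$. Treating the regions $|u_\pm|\le2\lambda'$ and $|u_\pm|>2\lambda'$ separately gives $\|u-\tilde u\|_2\le C\epsilon$.

\subsection{Proof of Lemma~\ref{pen}}

(a) Replace the integral in $P$ by a Riemann sum on a fine subdivision of each cell, and move each source to the nearest subdivision point in its cell. Smooth $(|z|-\varrho)_+^2$ by a narrow radial mollifier in $z$. By Bernstein's inequality, these steps change $P$ by at most $\epsilon(1+\|q\|_2^2)$, with $\epsilon$ as small as we like.

The radii $\varrho=1-sw$ and the occupation indicators at the subdivision points are bounded measurable functions of finitely many $\zeta_i$. Approximate them in mean square by smooth functions with bounded derivatives and values in $[1-s,1]$ and $[0,1]$, respectively. Approximate $\xi_i/|\xi_i|$ in the same way by a rotation-equivariant function. By the Cauchy--Schwarz inequality, this changes $P$ by at most $Y'(1+\|q\|_2)$, with $\E Y'^2$ as small as we like.

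The total change is thus at most $\frac\kappa2\|q\|_2^2+Y$, with $\E Y\le\kappa$. Multiply the modified penalty by $n$ and add $\frac\kappa2|c|^2$ to obtain $F$.

\medskip
(b) We always have $\dist(q,\cC_{s/2})^2\le C(1+P(q))$. So it is enough to show that the distance tends to zero with $P(q)$, uniformly in $n$ and in the signal. By Lemma~\ref{trunc} we may assume $\|q\|_\infty\le C$. Fix a small $\theta>0$. Call a cell \emph{bad} if it contains a point where $|q|>1-sw+\theta$, or a source where $|q(t_j)-v_j|>\theta$. As $q$ and $w$ are Lipschitz, the fraction of bad cells is at most $C\theta^{-3}P(q)$.

\emph{Removing the bad cells.} If there are none, put $O=1$. Otherwise identify the domain with the unit circle. Let $h$ be the Herglotz integral of the indicator of the bad cells, evaluated at radius $1-1/n$. Then $\re h>0$ everywhere and $\re h\ge c$ on the bad cells. Harnack's inequality gives $|dh/dt|\le C|h|$. Also $\|h\|_2\to0$ as $P(q)\to0$. Put
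\[
O=\big(1+\theta^{-1}(h/c)^\theta\big)^{-1}.
\]
This function has nonnegative spectrum, and $|O|\le1$, $|\arg O|\le C\theta$ and $|dO/dt|\le C\theta$. On the bad cells $|O|\le\theta$. Moreover $\|1-O\|_2\to0$ as $P(q)\to0$.

Apply \eqref{cut} to $u=q-q^\circ$ with $O_\pm=O$. The bounds on $dO/dt$ and $\arg O$ give $\|\tilde u-|O|u\|_\infty\le C\theta$. So $q_1=q^\circ+\tilde u\in\cH$ is uniformly within $C\theta$ of the convex combination $|O|q+(1-|O|)q^\circ$. It therefore satisfies every constraint of $\cC_s$ up to $C\theta$. Also $\|q_1-q\|_2\le C\|1-O\|_2$.

\emph{Making the constraints exact.} Since $|q_1|$ is within $C\theta$ of its maximum at $t_j$, we have $\beta_j=\re\bar v_jq_1'(t_j)=O(\sqrt\theta)$. Put
\[
q_2=q_1+U\big((v_j-q_1(t_j),\,-\beta_jv_j)_j\big),
\]
so that $\|q_2-q_1\|_\infty\le C\sqrt\theta$ and $q_2(t_j)=v_j$. The function $\phi=|q_2|^2$ satisfies $\phi'(t_j)=0$, $|\phi'''|\le C$ and $\phi\le(1-sw)^2+C\sqrt\theta$.

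Evaluating at distance $\theta^{1/6}$ from $t_j$ gives $\phi''(t_j)\le-4s+C\theta^{1/6}$. For small $\theta$, Taylor's formula then yields $\phi\le1-sw$ within this distance of $T$. Farther away $w\ge\theta^{1/3}$, and the same inequality follows from the upper bound on $\phi$. Thus $q_2\in\cC_{s/2}$, and $\|q_2-q\|_2\le C\sqrt\theta+C\|1-O\|_2$.

\section{Proof of Lemma~\ref{limit}}

Constants may depend on $F$, $p$ and $M$. We transplant an optimizer from length $n$ to any much larger length $n'$, and so prove $\limsup\cG_{n'}\le\liminf\cG_n$.

\emph{Bounded spectrum.} Let $q$ attain $\cG_n(M)$, and put $m_\omega=\E|c_\omega|^2$. It also attains \eqref{mm}. It then minimizes the majorant in \eqref{swap} with $a_\omega=\sigma_\omega\sqrt{(1-p)/m_\omega}$, where we impose $c_\omega=0$ if $m_\omega=0$. So $q$ is the pointwise minimizer of an energy \eqref{energy} on a coordinate subspace. The proof of \eqref{mom} gives $m_\omega\le C$. Moreover, $q$ is equivariant under both symmetries. Hence $\E c_\omega=0$, and $\E\bar c_\nu c_\omega=\E\bar g_\nu c_\omega=0$ for $\nu\ne\omega$.

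\emph{Slowly varying spectrum.} Fix a large integer $L$. For $1\le j\le L$, evaluate $q$ at the inputs $\xi_i\bar e_j(i)$ and $g(i)\bar e_j(i)$, and shift its coefficients cyclically by $j$. This preserves the deficit and the equivariance. It changes $\E F/n$ by $o(1)$ as $n\to\infty$. Indeed, each $\Phi_l$ is rotation invariant, $e_j$ varies by $O(L/n)$ on a cell, and at most $L$ coefficients wrap around.

Replace $q$ by the average of these $L$ versions. By convexity the objective grows by at most $o(1)$. Now $m_\omega$ and $\alpha_\omega=\E\bar g_\omega c_\omega$ change by $O(1/L)$ between cyclically adjacent frequencies.

\emph{Tiling.} Cut $\Z_{n'}$ into blocks of length $n$. Regard the variables $\zeta_i,\xi_i,g(i)$ in each block as $n$-periodic, and evaluate $q$ on them. Concatenate the resulting integer samples, putting zeros on the leftover part. Let $\tilde q$ be the polynomial with these samples.

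The blocks are independent and centered, and distinct frequencies within a block are uncorrelated. So, up to a factor $1-O(n/n')$, the moments $\tilde m_{\omega'}$ and $\tilde\alpha_{\omega'}$ of $\tilde q$ are averages of the $m_\omega$ and $\alpha_\omega$. The weights are Fej\'er weights centered at $\omega'n/n'$, and they have mass $O(L^{-1/2})$ beyond cyclic distance $\sqrt L$. Therefore
\[
\dft_p(\tilde q)\le\dft_p(q)+CL^{-1/4}+o(1)\qquad\text{as }n'\to\infty .
\]

It remains to compare the values of $F$. At both lengths, the values at $i+u_l$ arise from the integer samples through the multiplier $\vartheta\mapsto e^{2\pi i\vartheta u_l}$ on $(-1/2,1/2)$. Approximate this multiplier in $L_2$ by a fixed finite filter. Since $m_\omega$ and $\tilde m_{\omega'}$ are bounded, the change in the normalized expectation of $F$ is as small as we like, at both lengths. With the finite filter, the terms of the two sums have the same laws, except for a fraction $O(1/n+n/n')$ near block boundaries. Those terms have bounded expectation. Let $n'\to\infty$, then $n\to\infty$ along a sequence attaining the lower limit, and finally $L\to\infty$.

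\section{Proof of Lemma~\ref{word}}\label{appC}

Every quantity below is built from polynomials of bounded degree in the independent Bernoulli variables that define $T$ and $\Omega_1$. By Bonami's hypercontractive inequality \cite[Chapter 10]{OD}, each fixed moment of such a polynomial is bounded by a constant times its $L_2$ norm. The constant depends only on the degree, the order of the moment, $\rho$ and $p'$. So second-moment bounds hold for all indices at once, with high probability and a loss of $n^{o(1)}$.

Put $u=We_\omega$. Translation invariance gives $\E|u(t)|^2\le1$, so all moments of $u(t)$ are bounded. Resample one variable. By telescoping, $u$ changes by a bounded number of terms
\[
\pm\langle W_2'e_\omega,h\rangle\,W_1h .
\]
Here $h$ is the unit vector $\sqrt n\,\mathbf 1_{\{t\}}$ or $e_\nu$ attached to that variable. The operator $W_1$ is a product in the original variables, and $W_2'$ is a product in the resampled ones. For each $W_1$ and each fixed vector $y$, we have $\sum_h|\langle W_1h,y\rangle|^2\le2\|y\|_2^2$.

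For spatial $h$, the scalar $\langle W_2'e_\omega,h\rangle$ is $O(n^{-1/2})$ in every moment. Given $\Omega_1$, the entry $W_{\nu\omega}$ with $\nu\ne\omega$ has mean zero, by translation invariance. The Efron--Stein inequality in the spatial variables gives $\E|W_{\nu\omega}|^2=O(1/n)$. This proves the first claim. Applied to $W_2'$, it also shows that the scalar is $O(n^{-1/2})$ in every moment for all $h\ne e_\omega$.

Now apply the Efron--Stein inequality in all variables except $\mathbf 1\{\omega\in\Omega_1\}$. It gives conditional variance $O(1/n)$ for $W_{\omega\omega}$. If $u'$ denotes the resampled vector, then $\|u\|_4^4$ changes by
\[
4\re\langle u'-u,|u|^2u\rangle+O\big((\|u\|_\infty^2+\|u'\|_\infty^2)\|u'-u\|_2^2\big).
\]
The squares of these changes sum to $n^{-1+o(1)}$ in expectation. Both quantities are therefore within $o(1)$ of their conditional means, for all $\omega$. The conditional mean of $\|u\|_4^4$ is bounded, which completes the proof.

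\end{document}
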